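# Current algebra from the lattice WZW functional integral

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a lattice regularization of the WZW functional integral, with the Wess-Zumino term given by the holonomy of a level $k$ gerbe over a compact simple Lie group, produces affine current algebras in the scaling limit. At every bare coupling and in every pure vacuum, all correlation functions of the Noether currents converge to those of holomorphic and antiholomorphic Kac-Moody currents whose integer levels differ by $k$. For large $k$, and for couplings in a window around the classical conformal value, the limit is exactly the current algebra of the level $k$ WZW theory.

## 1. Introduction

The WZW model is defined formally by an integral over maps from a surface to a compact group $G$. Witten [1] argued that the sigma model with a Wess-Zumino term of level $k$ is massless, and that at long distances its currents generate two affine algebras of level $k$. The algebraic solution of the theory [2] starts from this conclusion. The integrand is well understood. Its Wess-Zumino factor is the holonomy of a gerbe [3], constructed explicitly by Meinrenken [4] for simply connected groups and by Gawędzki and Reis [5] for all compact connected simple groups. The present paper concerns the integral.

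The main difficulty is that the integrand is complex. For the non-compact target $SL(2,\mathbb C)/SU(2)$ a probabilistic construction exists [6]. For compact groups, lattice regularizations have been proposed, most recently in refs. [7, 8, 9], and ref. [9] gives evidence that one of them flows to the WZW theory. Anomalies are also known to exclude a symmetric gapped ground state in spin chains [10]. To our knowledge, however, the current algebra had not been derived from a regularized integral over $G$-valued fields. We derive it here for the square lattice sigma model multiplied by the gerbe holonomy of the interpolated field. The results, stated in Sect. 2.4, use neither integrability nor a renormalization group expansion. They may be compared with the recent proofs of exponential decay, at all couplings, for the $SU(2)=S^3$ model without the Wess-Zumino term [11, 12].

Our tool is reflection positivity [13, 14], and several ideas are borrowed. The splitting of a conserved current into chiral parts at a critical point is due to Affleck [15]. Patrascioiu and Seiler [16] used reflection positivity to obtain sign and monotonicity properties of lattice current correlations. The route from a spectral representation of the two-point function to harmonicity of all correlations was taken for the six-vertex model in ref. [17]. The joint use of axis and diagonal mirrors to obtain rotation invariance, and estimates by operators attached to slabs, appear in work on ferromagnets; see [18] and the references there. These lattice results concern positive measures.

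For complex weights, even the existence of a state positive in all mirrors needs a proof. We obtain one by folding a finite system at random (Appendix A). Sect. 3 proves sharp bounds on all current correlations, and Sects. 4 and 5 identify their limit up to two non-negative integers. A monotonicity property bounds these integers by quantities at a fixed lattice scale. Sect. 6 evaluates those semiclassically and shows that the integers vanish.

## 2. WZW model on the lattice

### 2.1. Amplitudes

Let $G$ be a compact connected simple Lie group, not necessarily simply connected, with Lie algebra $\mathfrak g$. The invariant form $\operatorname{tr}XY$ on $\mathfrak g^{\mathbb C}$ gives the long roots squared length 2, and $\langle X,Y\rangle=-\operatorname{tr}XY$ is positive on $\mathfrak g$. Fix a gerbe with connection of curvature
$$H=\tfrac{k}{12\pi}\operatorname{tr}(g^{-1}dg)^3,\qquad k\ge1 .$$
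The possible levels and gerbes are described in [5]. Fix also $r>0$, depending only on $G$, such that balls of radius $10r$ are convex and each lies in a member of a fixed good cover of $G$.

We write $z=x+iy$ for points of the plane. The lines $x\in\frac12\mathbb Z$, $y\in\frac12\mathbb Z$ and $x\pm y\in\mathbb Z$ are called *mirrors*. They cut the plane into right triangles, whose legs are the bonds of the square lattice $(\frac12\mathbb Z)^2$. Each site $v$ of that lattice carries a spin $g_v\in G$. The group generated by the reflections acts simply transitively on the triangles. It contains the translations by $\mathbb Z^2$ and the rotations by $\pi/2$ about the centres of the *cells* $z+[0,1]^2$, $z\in\mathbb Z^2$.

A *kernel* is a bounded measurable function $K(g_0,g_1,g_2)$ of the spins of a base triangle, with $g_0$ at the right angle. A reflection $\theta$ acts on functions of the spins by moving the sites and taking the complex conjugate. We denote by $K_t$ the kernel $K$ transported in this way to a triangle $t$.

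A triple of spins of diameter less than $4r$ extends to a map $\hat g:t\to G$. Map the hypotenuse to a geodesic, and join its points to $g_0$ by geodesics. The local formula for the holonomy of $\hat g$ [3] requires an index of the cover for each simplex. Choose a measurable index $i(g)$ whose set contains the $10r$-ball about $g$, and evaluate it at the first vertex of each simplex. Near $g=1$ we take $i(g)$ constant, with the radial primitive of $H$ as the curving. The local formula then reads
$$\operatorname{Hol}(\hat g)=\prod_t u_t \tag{2.1}$$
for a kernel $u$ of modulus one. The individual factors $u_t$ are only measurable.

The weight of a triangle is $w=uW$. Here $W\geq0$ is any non-zero smooth kernel, invariant under $G\times G$ and supported on triples of diameter at most $2r$. The standard choice is
$$W=\chi(|\xi_1|)\,\chi(|\xi_2|)\,\exp\Big[-\tfrac{\beta}{16\pi}\big(|\xi_1|^2+|\xi_2|^2\big)\Big],\qquad \xi_j=\log(g_jg_0^{-1}), \tag{2.2}$$
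with a fixed smooth cutoff $\chi\ge0$, equal to 1 near 0 and vanishing beyond $r$. It discretizes the action $\frac{\beta}{8\pi}\int|g^{-1}dg|^2$. The classical WZW model has $\beta=k$.

### 2.2. Vacua

For $L$ a power of 2, let $Z_L(K)$ be the Haar integral of $\prod_tK_t$ on the torus with periods $(L,\pm L)$. This torus has $16L^2$ triangles. Put
$$\|K\|=\lim_{L\to\infty}Z_L(K)^{1/16L^2}.$$

**Lemma 1.** *The sequence is non-increasing, and its limit is a seminorm with $0<\|K\|\le\sup|K|$ for $K\neq0$. If a kernel $F(t)$ is given for each triangle of the plane, equal to 1 for all but finitely many $t$, then*
$$\Big|\int\prod_tF(t)_t\,\prod_v dg_v\Big|\le\prod_t\|F(t)\|. \tag{2.3}$$

The proof is in Appendix A. We rescale $W$ so that $\|w\|=1$.

An *insertion* $O$ on a finite set $S$ of triangles is a finite sum of products $\prod_{t\in S}F(t)_t$. It is meant to replace the weights $\prod_{t\in S}w_t$ in the functional integral. Accordingly, we identify $O$ with $Ow_t$ for $t\notin S$. Insertions on disjoint sets may be multiplied. We write $O(z)$ for the translate of $O$ by $z\in\mathbb Z^2$, and $\|O\|$ for the infimum of $\sum\prod\|F(t)\|$ over the representations of $O$.

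**Definition.** A *vacuum* is a linear functional $\omega$ on insertions such that

1. $\omega$ equals 1 on the empty insertion, and $|\omega(O)|\le\|O\|$;
2. $\omega(O)=0$ if the integral of $O$ over the spins at the interior sites of $S$ vanishes;
3. for every mirror, $\omega(\theta O)=\overline{\omega(O)}$, and $\omega(\theta O\cdot O)\ge0$ if $O$ lies on one side of the mirror.

These are the chessboard bound, the Gibbs property and reflection positivity. Vacua form a compact convex set. Its extreme points are called *pure*.

### 2.3. Currents

An element $X=(X_L,X_R)\in\mathfrak g\oplus\mathfrak g$ generates the flow $g\mapsto e^{sX_L}ge^{-sX_R}$. One has $\iota_XH=d\eta$, where
$$\eta=-\tfrac k{4\pi}\big(\langle X_L,dg\,g^{-1}\rangle+\langle X_R,g^{-1}dg\rangle\big),\qquad \iota_X\eta=-\kappa,\qquad \kappa=\tfrac k{4\pi}\big(|X_L|^2-|X_R|^2\big).$$
Let $f$ be a real function on the sites, extended affinely to the triangles. Let $g^f$ be the configuration in which $g_v$ has flowed for time $f(v)$, and let $\delta_f$ be the derivative along $s\mapsto g^{sf}$. On smooth functions $V$ of the spins of $t$, supported on triples of diameter at most $2r$, define
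$$D_t(f)=\delta_f+i\int_t\hat g^*\iota_{\delta_f\hat g}H-i\oint_{\partial t}f\,\hat g^*\eta . \tag{2.4}$$

**Lemma 2.** *If the gradient of $f$ is small, then*
$$u_t\,e^{D_t(f)}V=(u_tV)(g^f)\prod_{e\subset\partial t}\varphi_e(g). \tag{2.5}$$
*The phase $\varphi_e$ depends only on $f$ and $g$ at the ends of the oriented edge $e$. It is inverted when $e$ is reversed, and it equals 1 if $f$ vanishes on $e$. Moreover $D_t(1)=\delta_1$ and*
$$[D_t(f),D_t(h)]=-2i\kappa\int_tdf\wedge dh . \tag{2.6}$$

**Proof.** The triples $g^{sf}$, $0\le s\le1$, define a map of a prism to $G$. The holonomy of its boundary is $\exp i\int H$. Compute this holonomy by the local formula, making the choices on each lateral edge or face depend only on the path of the corresponding site or edge. The top and bottom give $u_t(g^f)/u_t(g)$. The lateral faces, together with the last term of (2.4), give the phases $\varphi_e$.

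Stokes' theorem gives $D_t(1)=\delta_1$, and this operator commutes with $D_t(h)$ by invariance. Since $dH=0$, the commutator (2.6) is a sum of edge terms. By antisymmetry each has the form $c_e\int_e(h\,df-f\,dh)$, with $c_e$ a function of the two spins of $e$. Taking $f=1$ shows that the three functions $c_e$ coincide, so they are constant. At a constant triple only the last term of (2.4) contributes, and $c_e=i\kappa$. $\square$

We also write $D_t(f)$ for the insertion $u_tD_t(f)W_t$. Several operators on one triangle are composed in the order written. In the product of (2.5) over all triangles the phases cancel. The Gibbs property therefore gives the Ward identity
$$\omega\Big(\sum_tD_t(f)\,O\Big)=0 \tag{2.7}$$
for finitely supported $f$ and for insertions $O$ built from kernels $uV$.

Let $D_x(z)$ and $D_y(z)$ be the sums of $D_t(x)$ and $D_t(y)$ over the cell $z$. Let $E(z)$ be the same sum for the function $(x-x_c)(y-y_c)$, where $(x_c,y_c)$ is the centre of the cell. Rotation invariance gives $\omega(E)=0$. If $f$ is given on $\mathbb Z^2$ and extended bilinearly to the sites, then
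$$\sum_tD_t(f)=\sum_z\big[f_x(z)D_x(z)+f_y(z)D_y(z)+f_{xy}(z)E(z)+f_c(z)\delta_1(z)\big]. \tag{2.8}$$
Here $f_x,f_y$ are the mean slopes on the cell, $f_{xy}$ is the mixed difference, and $f_c$ is the central value. The last term annihilates $W$ and all currents formed with the same $X$. The *lattice currents* are
$$J^X=-\pi(D_x-iD_y),\qquad \bar J^X=-\pi(D_x+iD_y), \tag{2.9}$$
extended complex-linearly in $X$. Subscripts $L,R$ indicate that $X$ lies in the first or the second summand. For slowly varying fields and $\beta=k$, the currents reduce to $J_L=-k\,\partial g\,g^{-1}$, $\bar J_R=k\,g^{-1}\bar\partial g$ and $\bar J_L=J_R=0$.

### 2.4. Statement of the results

The Kac-Moody correlators of level $l$ are defined by $\langle1\rangle=1$ and
$$\Big\langle J^X(z)\prod_iJ^{X_i}(z_i)\Big\rangle=\sum_i\Big\langle\Big(\frac{l\operatorname{tr}XX_i}{(z-z_i)^2}+\frac{J^{[X,X_i]}(z_i)}{z-z_i}\Big)\prod_{j\ne i}J^{X_j}(z_j)\Big\rangle . \tag{2.10}$$
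The antiholomorphic ones have conjugated positions. By the *rescaled correlation functions* we mean
$$a^{-m-m'}\,\omega\Big(\prod_{i=1}^mJ^{X_i}(z_i/a)\prod_{j=1}^{m'}\bar J^{Y_j}(z'_j/a)\Big), \tag{2.11}$$
with the arguments rounded to $\mathbb Z^2$. Limits as $a\to0$ are locally uniform on the set of distinct points.

**Theorem 1.** *For every $G$, $k$ and $W$ there is a vacuum. It is a limit of normalized finite-volume integrals with suitable boundary weights.*

**Theorem 2.** *For every $G$, $k$, $W$ and every pure vacuum there are integers $n_L,n_R\ge0$ such that the functions (2.11) converge to products of four Kac-Moody correlators. The levels of $J_L,\ \bar J_L,\ J_R,\ \bar J_R$ are*
$$k+n_L,\qquad n_L,\qquad n_R,\qquad k+n_R .$$
*In particular, the model is massless at every coupling.*

**Theorem 3.** *There is $k_0=k_0(G,\chi)$ with the following property. Let $k\ge k_0$, and let $W$ be given by (2.2) with $|\beta-k|\le\sqrt k$. Then, in every vacuum, the functions (2.11) converge to the current correlators of the level $k$ WZW theory. That is, the conclusion of Theorem 2 holds with $n_L=n_R=0$.*

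## 3. Bounds on the currents

### 3.1. Slabs

Fix a vacuum. The insertions above a mirror, with the form $\omega(\theta O'\cdot O)$, give a Hilbert space. The empty insertion is a unit vector $\Omega$.

An insertion $O$ in the slab between two parallel mirrors maps the space of the upper mirror to that of the lower one, by $P\mapsto OP$. We call the norm of this operator the *slab norm* of $O$. The adjoint is given by the reflected slab. Iterating the Schwarz inequality therefore bounds the slab norm by
$$\sup_P\ \limsup_{N\to\infty}\ \big|\omega(\text{chain of }2N\text{ alternately reflected slabs, closed by }P\text{ and }\theta P)\big|^{1/2N}. \tag{3.1}$$
In particular, the slab norm is at most $\|O\|$. Slab norms are submultiplicative under stacking. The translation $T$ by two mirror spacings is a positive contraction fixing $\Omega$.

We shall estimate the chain in (3.1) by cutting it along mirrors of another direction. Each piece of the chain that can be given its own slab in that direction contributes its slab norm. Each remaining piece contributes at most its norm $\|\cdot\|$. The ends contribute a factor independent of $N$. We call this procedure *slicing*.

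Let $O$ lie in $|x|+|y|\le R_0$, where $R_0\ge2$. For $\nu\in\{x,y,x+y,x-y\}$ and an integer $R\ge R_0$, let $|O|_{\nu,R}$ be its norm in the slab $|\nu|\le R$. For $1\le R<R_0$ put $|O|_{\nu,R}=\|O\|$. We say that $O$ has *order $d$ with constant $A$* if
$$|O|_{\nu,R}\le AR^{-d}\quad\text{for all }\nu\text{ and }R. \tag{3.2}$$
Every insertion has order 0. Write $\nabla_xO=O(1)-O$ and $\nabla_yO=O(i)-O$.

**Lemma 3.**

(a) *If (3.2) holds for $\nu=y$, or for $\nu=x$, then it holds for all $\nu$ with constant $9^dA$.*

(b) *If $O$ has order $d$ with constant $A$, then $\nabla_x^mO$ and $\nabla_y^mO$ have order $d+m$ with constant $A(Cm)^m$, where $C=C(R_0,d)$.*

*Both statements remain true if $R$ is restricted to $R\le R_1$ throughout.*

(c) *Let $O_i$ have order $d_i$ with constant $A_i$. Let $(z_i/R)$ range over a compact set of configurations of distinct points in the strip $|y|<1$. For large $R$, the norm of $\prod O_i(z_i)$ in the slab $|y|\le R$ is at most $\prod A_i(cR)^{-d_i}$, where $c>0$ depends only on the compact set.*

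**Proof.** (a) Slice the chain of an axis slab diagonally, and the chain of a diagonal slab horizontally. This gives
$$|O|_{x,R},\ |O|_{y,R}\le\big(|O|_{x+y,R}|O|_{x-y,R}\big)^{1/2},\qquad |O|_{x\pm y,R}\le\big(|O|_{x,\lfloor R/2\rfloor}|O|_{y,\lfloor R/2\rfloor}\big)^{1/2}.$$
Since $\lfloor R/2\rfloor\ge R/3$ for $R\ge2$, the claim follows by induction on $R$.

(b) Let $R\ge4(R_0+m)$, and let $\hat O$ be the operator of the slab $|y|\le\lfloor R/2\rfloor$. Moving $O$ up by one unit transfers a factor $T$ from one side of $\hat O$ to the other. Hence the operator of $\nabla_y^mO$ is
$$\sum_j\pm\tbinom mj(1-T)^jT^{R'}\,\hat O\,(1-T)^{m-j}T^{R''},\qquad R',R''\ge R/4 .$$
Now use $\|(1-T)^jT^{R'}\|\le(j/R')^j$. For smaller $R$ use $\|\nabla_y^mO\|\le2^mA$. Then apply (a).

(c) By compactness it suffices to treat a neighbourhood of one configuration. Enclose each group of its points of equal height in a thin horizontal slab centred at that height. Choose the thickness so that no horizontal distance within the group is an integer multiple of it. In the chain of this slab, the values of $x+y$ at all copies of all points are then separated by a fixed multiple of $R$. Slice the chain diagonally, and stack the thin slabs. $\square$

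**Lemma 4.** *For insertions $O,P$, the limit of $\omega(P\cdot O(z))$ as $z\to\infty$ exists. It does not change when $O$ is rotated by $\pi/2$. If $\omega$ is pure, $T^m$ converges strongly to the projection on $\Omega$.*

The proof is in Appendix B.

### 3.2. The order of the currents

**Lemma 5.** *The insertions $D_x$ and $D_y$ have order 1, with a constant independent of the vacuum.*

**Proof.** Suppose that they have order $d\in\{0,\frac13,\frac56\}$, and put $\alpha=\min(2d,1)$. We show that they have order $d'=(1+\alpha)/2$. The three steps $0\to\frac12$, $\frac13\to\frac56$ and $\frac56\to1$ then prove the lemma. By rotation it suffices to treat $D_x$.

*Twisting.* We use a slow twist, as in ref. [19]. Let $L$ be large. Let $f(x)$ be compactly supported, with slope $h_j$ on $[j,j+1]$. Take $h_j=1/L$ for $0\le j<L$, take $h_j=-1/L$ on a distant interval of length $L$, and take $h_j=0$ elsewhere. Let $T(s)$ be the operator of the layer $0\le y\le1$ with weights $u_te^{sD_t(f)}W_t$. It is smooth in norm for $|s|\le1$, and
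$$A:=T'(0)=\sum_jh_jD_x(j),\qquad B:=T''(0)=\sum_{j,j'}h_jh_{j'}D_x(j)D_x(j').$$
Let $U(s)$ act on an insertion above $y=0$ as follows. Include in the insertion the weights adjacent to the support of $f$ on that line. Then replace $g$ by $g^{sf}$ on the line, and multiply by the phases $\varphi_e$ of its edges. The Gibbs property and the invariance of the Haar measure show that $U(s)$ is unitary. By (2.5),
$$T(s)=U(s)TU(s)^{-1},\qquad T''(s)=U(s)BU(s)^{-1}. \tag{3.3}$$

*The second derivative.* We claim that
$$\|BT^m\|\le Cm^{-\alpha}\qquad(1\le m\le L), \tag{3.4}$$
uniformly in the position of the distant interval. The operator $T^mB^2T^m$ is a weighted sum of slabs of thickness $P=2m+2$. Each has four currents, at abscissae $j_1,\dots,j_4$ in the two middle layers. Let $\varrho_i=\min_{l\ne i}\operatorname{dist}(j_i-j_l,P\mathbb Z)$. Diagonal slicing bounds the norm of such a slab by $C\prod_i(1+\varrho_i)^{-d}$.

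The image of the measure $|h|$ on $\mathbb Z/P$ is at most a constant times the uniform probability. It therefore suffices to average this product over four uniform points of $\mathbb Z/P$. Discard the largest of the four cyclic gaps, and let $\gamma_1,\gamma_2,\gamma_3$ be the other three, each increased by one. The product is at most
$$\gamma_1^{-d}(\gamma_1^{-d}+\gamma_2^{-d})(\gamma_2^{-d}+\gamma_3^{-d})\gamma_3^{-d}.$$
Over $1\le\gamma\le P$, the mean of $\gamma^{-2d}$ is $O(P^{-\alpha})$ and that of $\gamma^{-d}$ is $O(P^{-\alpha/2})$. Thus the average is $O(P^{-2\alpha})$, which proves (3.4).

Put $\mathcal N=1-T+1/L$. For dyadic $e$, let $\Pi_e$ be its spectral projection on $[e,2e)$. From (3.4) and $\|B\|\le C$ we get
$$\|\Pi_eB\Pi_{e'}\|\le C\min(e,e')^\alpha\le CL^{1-\alpha}\min(e,e').$$
The Schur test, applied to $\mathcal N^{-1/2}B\mathcal N^{-1/2}$, gives $\pm B\le\Lambda^2\mathcal N$ with $1\le\Lambda\le CL^{(1-\alpha)/2}$.

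*The first derivative.* For a vector $\psi$, the function $e(s)=\langle\psi,(1-T(s)+1/L)\psi\rangle$ is non-negative. By (3.3) it satisfies $e''\le\Lambda^2e$. Hence
$$0\le e(\pm1/\Lambda)\le e(0)\cosh1\pm\Lambda^{-1}e'(0)\sinh1,$$
so that $\pm A\le2\Lambda\mathcal N$. Send the distant interval to infinity. Its contribution tends weakly to zero by Lemma 4, because $D_x$ is odd under the rotation by $\pi$. Sandwiching between powers of $T$, we obtain
$$\Big|\frac1L\sum_{0\le j<L}D_x(j)\Big|_{y,R}\le C\Lambda/L\le CL^{-d'}\qquad(R\ge2L). \tag{3.5}$$

*Removal of the average.* The difference between $D_x$ and this average is a combination of horizontal translates of $\nabla_xD_x$, with coefficients of total size at most $L$. Let $A_*$ be the best constant in (3.2) for $D_x$, with exponent $d'$ and $R\le R_1$. Take $L=\lfloor\epsilon R\rfloor$. Then (3.5) and Lemma 3(a,b) give $A_*\le C_\epsilon+C\epsilon A_*$. For small $\epsilon$, this bounds $A_*$ independently of $R_1$. $\square$

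### 3.3. Subsequential limits

From now on $\omega$ is pure. Let the $O_i$ have orders $d_i$. By Lemma 3, the functions $a^{-\sum d_i}\omega(\prod O_i(z_i/a))$ and all their difference quotients are locally bounded at distinct points. Along a subsequence they converge to smooth functions, which we denote by $\langle\prod O_i(z_i)\rangle$. These are translation invariant and reflection positive for all lines in the four directions.

The factor $(Cm)^m$ in Lemma 3(b) makes the limits real analytic in each point along vertical lines. This gives the following continuation principle.

**Lemma 6.** *Let $Q$ be a linear combination of derivatives of limit fields. Suppose that $\langle\theta Q(z)\,Q(z)\rangle=0$ for $y>0$, where $\theta$ is the reflection in the real axis. Then all limit correlations containing $Q$ vanish. In particular, an insertion $O$ rescaled with order 0 may be replaced in the limit by the number $\omega(O)$.*

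**Proof.** By the Schwarz inequality, a correlation vanishes when $Q$ lies above all the other points. Continue along the vertical lines that avoid those points, and then use continuity. For $Q=O-\omega(O)$ the hypothesis follows from Lemma 4. $\square$

Since $\omega(E)=0$, the term containing $E$ in (2.8) drops out of the limiting Ward identities.

## 4. The two-point function

Fix a unit vector $X$ in one summand of $\mathfrak g\oplus\mathfrak g$. Then $\kappa=k/4\pi$ for the left summand and $\kappa=-k/4\pi$ for the right one. Put
$$\Pi_{\mu\nu}(z)=\omega\big(D_\mu(z)D_\nu(0)\big),\qquad M_{\mu\nu}(q,p)=-\sum_{z\in\mathbb Z^2}e^{-i(qx+py)}\,\Pi_{\mu\nu}(z).$$
The function $\Pi$ is even, and its differences of order $m$ are $O(|z|^{-2-m})$. Summation by parts on dyadic annuli shows that $M$ is smooth away from the origin of the momentum torus. Its derivatives of order $m\ge1$ are $O(|(q,p)|^{-m})$.

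Take the Fourier transform of (2.7) with $O=D_\nu(0)$. The transform of $\omega(E(z)D_\nu(0))$ is also smooth away from the origin, and the symbol of $f_{xy}$ vanishes on both axes. Using (2.6) as well, we find for $p,q\ne0$
$$M_{x\nu}(q,0)=0,\qquad M_{y\nu}(0,p)=0,\qquad M_{xy}(0,p)=2i\kappa . \tag{4.1}$$

Let $\Gamma_q(y)=\sum_xe^{-iqx}\Pi_{xx}(x+iy)$. It is continuous in $q$, and reflection positivity makes it non-negative for $y\neq0$. For $q\ne0$ its sum over $y$ vanishes, by (4.1). Hence $-\sum_{|y|\le m}\Gamma_q(y)\ge0$, and this persists at $q=0$. The number
$$\rho=-\sum_y\Gamma_0(y)$$
is therefore finite and non-negative, and
$$M_{xx}(0,p)=\rho+\sum_y\Gamma_0(y)(1-\cos py)\ \ge\ \rho,\qquad \lim_{p\to0}M_{xx}(0,p)=\rho . \tag{4.2}$$
Together with the gradient bound, (4.1) and (4.2) show that $M$ is bounded.

**Lemma 7.** *Every limit correlation of currents is holomorphic in the positions of the $J$'s and antiholomorphic in the positions of the $\bar J$'s.*

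**Proof.** Along a further subsequence, $M(aq,ap)$ converges boundedly, and smoothly away from the origin, to a function $M^\infty$. Away from $z=0$, its inverse Fourier transform is $-\langle D_\mu(z)D_\nu(0)\rangle$.

Apply (2.7) to $D_\nu(0)$ with the test function $a^{-1}f(az)$, where $f$ is smooth. By Lemma 6, $\omega(E(z)D_\nu(0))=o(1/|z|)$, so the $E$ term tends to zero. Hence $qM^\infty_{x\nu}+pM^\infty_{y\nu}=0$. The real part of $M$ is a symmetric matrix, by (2.6). Thus
$$\operatorname{Re}M^\infty=\begin{pmatrix}p^2&-qp\\-qp&q^2\end{pmatrix}F(q,p),$$
where $F$ has the symmetries of the square. By (4.2), $F=\rho/(q^2+p^2)$ on the axes. By the gradient bound, $p^2F(q,p)\to\rho$ as $p\to\infty$ at fixed $q$.

Consider any of the four mirror directions, with tangential momentum $q'\ne0$ and normal momentum $p'$. The normal component of $D$ is odd under the reflection. Reflection positivity then shows that $c(s)=\int e^{ip's}F\,dp'$ defines a positive kernel $c(s+s')$ on $s,s'>0$. A bounded continuous function with this property is the Laplace transform of a positive measure on $[0,\infty)$ [20]. Since $c$ is even and tends to zero,
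$$F=\int\frac{\mu_{q'}(dE)}{p'^2+E^2},\qquad \mu_{q'}\ge0 . \tag{4.3}$$
If $\rho=0$, this gives $F=0$. Otherwise (4.3) and the Schwarz inequality show that $1/F$ is concave in $p'^2$.

Take first the horizontal mirrors. As a function of $p^2$, $1/F$ is concave, starts at $q^2/\rho$ and has asymptotic slope $1/\rho$. Therefore
$$1/F-(q^2+p^2)/\rho\ \ge\ 0 .$$
Take next the diagonal mirrors. The same difference is concave in $p'^2$. It vanishes at the interior point $p'^2=q'^2$, which lies on a coordinate axis. Being non-negative, it vanishes identically. Hence $F=\rho/(q^2+p^2)$ everywhere.

It follows that $\operatorname{Re}\langle D_\mu(z)D_\nu(0)\rangle$ has zero divergence and zero curl for $z\ne0$. If $Q$ is the divergence or the curl of $D$, the real number $\langle\theta Q\,Q\rangle$ therefore vanishes. Lemma 6 now gives the Cauchy-Riemann equations. $\square$

The limiting two-point functions are $O(|z|^{-2})$ at all distances, so
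$$\langle J^X(z)J^X(0)\rangle=-\frac{k_+}{z^2},\qquad \langle\bar J^X(z)\bar J^X(0)\rangle=-\frac{k_-}{\bar z^2}.$$
By (4.1), the Fourier transforms of the lattice functions at $(0,p)$ are $-\pi^2(M_{xx}(0,p)\pm2\kappa)$. The transforms of the principal values of $z^{-2}$ and $\bar z^{-2}$ equal $\pi$ there. Boundedness of $M$ allows only a constant as a contact term. That constant vanishes, because both functions are odd under the rotation by $\pi/2$. We obtain
$$k_\pm=\pi(\rho\pm2\kappa). \tag{4.4}$$
These numbers do not depend on the subsequence, and $k_+-k_-=\pm k$. For the left summand, (4.2) also gives
$$k_-\ \le\ -\frac1\pi\sum_{z\in\mathbb Z^2}e^{-ipy}\,\omega\big(\bar J^X(z)\bar J^X(0)\big)\qquad(0<p\le\pi), \tag{4.5}$$
where the sum denotes the value of the smooth Fourier transform. For the right summand, the same holds for $k_+$ and $J$.

## 5. The current algebra

We now prove Theorem 2. Consider two currents at nearby points $z,w$ in a limit correlation, with no other point at the height of $w$. Apply Lemma 3(c) to a thin slab containing the pair. It shows that the correlation is $O(|z-w|^{-2})$. By continuity of Laurent coefficients, the poles have order at most two in all configurations.

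The product $J(z)\bar J(w)$ is regular. Indeed, the coefficients $c_m=\oint(z-w)^m\langle J(z)\bar J(w)\cdots\rangle dz$ satisfy $\partial_wc_m=-mc_{m-1}$, and $c_2=0$.

Apply (2.7) with a test function equal to 1 near $w$ and to 0 near the other points. Since $\delta_1J^Y=-J^{[X,Y]}$, the limit fixes the residue:
$$J^X(z)J^Y(w)=\frac{C^{XY}(w)}{(z-w)^2}+\frac{J^{[X,Y]}(w)}{z-w}+\text{regular}. \tag{5.1}$$
This formula defines the correlations of $C^{XY}(w)$. They are holomorphic in $w$.

Using two thin slabs, we see that $\langle C^{XY}(w')C^{XY}(w)\rangle$ is bounded uniformly in $w-w'\neq0$. It is therefore constant. For real $X,Y$ we have $\theta C^{XY}(w)=C^{XY}(\bar w)$. The argument of Lemma 6 then shows that $\partial_wC^{XY}$ vanishes in all correlations.

Since $C^{YZ}$ may be moved out of any contour, the Ward identity gives $C^{[X,Y],Z}+C^{Y,[X,Z]}=0$. Hence $C^{XY}$ vanishes between the two summands, and on each of them $C^{XY}=\mathbf k_+\operatorname{tr}XY$. Here $\mathbf k_+$ is a field independent of position, with mean $k_+$. The currents $\bar J$ give in the same way a field $\mathbf k_-$ with mean $k_-$.

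Purity of the lattice state does not by itself prevent the limit from being a mixture of different levels. This is excluded by the next lemma, proved in Appendix B.

**Lemma 8.** *For every product $\Phi$ of currents, $\langle\mathbf k_\pm\Phi\rangle=k_\pm\langle\Phi\rangle$.*

When one point tends to infinity, it has its own horizontal or vertical slab of growing width. By Lemma 5 the correlation then tends to zero. It is thus the sum of its polar parts, which is the recursion (2.10) with the levels (4.4). The recursion determines all correlations, so the limit exists without passing to a subsequence.

It remains to show that the levels are integers. Let $e$ be a suitably normalized long root vector in one summand. The product $J^e(z)^m$ is regular, and (2.10) gives
$$\big\langle\theta\big(J^e(z)^m\big)\,J^e(z)^m\big\rangle=m!\;k_+(k_+-1)\cdots(k_+-m+1)\,(2y)^{-2m}.$$
This is non-negative for all $m$, so $k_+$ is a non-negative integer. The same holds for $k_-$. Setting $n_L=k_-$ for the left summand and $n_R=k_+$ for the right one completes the proof of Theorem 2. $\square$

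## 6. Large level

We prove Theorem 3 first for pure vacua. Take a sequence $k\to\infty$ with $(\beta-k)/\sqrt k\to b$, and any pure vacua $\omega_k$. We shall show that
$$\limsup n_L\le b^2/4 . \tag{6.1}$$
For $|b|\le1$, integrality then forces $n_L=0$ for all large $k$. The argument for $n_R$ is the same, with left and right exchanged.

### 6.1. Uniform bounds

In this subsection $W$ is given by (2.2) without rescaling. Suppose that $|K|\le\exp[-ck(|\xi_1|^2+|\xi_2|^2)]$. Keeping only the bonds of a spanning tree in $Z_L(|K|)$ gives
$$\|K\|\le Ck^{-\dim G/4},$$
since there are two triangles per site.

For a lower bound on $\|w\|$, let $\mathcal B$ be the ball of radius $k^{-1/2}$ about 1. Multiplying a kernel by a unimodular function of one spin does not change $Z_L$. The indicator of $\mathcal B$ is the mean of two such functions. Hence $\|w\|\ge\|w1_{\mathcal B^3}\|$.

Lemma 1 holds for any probability measure in place of the Haar measure. We apply it to the normalized measure on $\mathcal B$, with a single triangle. On $\mathcal B^3$ we have $W\ge c$ and $u\to1$ uniformly. Therefore
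$$\|w\|\ge c\operatorname{vol}(\mathcal B)^{1/2}\ge c'k^{-\dim G/4}.$$

For a bond $e=(v,v')$, put $\phi_e=\sqrt k\,\log(g_{v'}g_v^{-1})$. The two estimates show that a monomial in the $\phi_e$, multiplied by the normalized weights, is an insertion of bounded norm. The bound depends on the degree, but not on $k$ or on the positions. Terms containing a derivative of $\chi$ have exponentially small norm.

### 6.2. The local limit

Along a subsequence, $\omega_k$ converges to a linear functional $\omega_\infty$ on polynomials in the $\phi_e$. By the Campbell-Hausdorff formula, the circulation of $\phi$ around each plaquette vanishes in the limit.

Apply (2.7) with $f$ equal to $k^{-1/2}$ at one site $v$ and to zero elsewhere. The boundary terms of (2.4) cancel, and the term containing $H$ is $O(k^{-1/2}|\phi|^2)$. We get
$$\omega_\infty(\partial_{v,X}P)=\frac1{4\pi}\,\omega_\infty\Big(P\sum_{e\to v}\langle X,\phi_e\rangle\Big), \tag{6.2}$$
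where $\partial_{v,X}$ shifts $\phi_e$ by $X$ on the bonds pointing to $v$.

These are the equations of the gradient $\phi^0$ of the lattice free field with weight $\exp[-\frac1{8\pi}\sum_e|\phi^0_e|^2]$. Order monomials by Wick's rule with the covariance of $\phi^0$. By (6.2), the moments $\omega_\infty(:\!\phi_{e_1}\cdots\phi_{e_m}\!:)$ are closed and co-closed in each bond variable. They are also bounded. Bounded harmonic functions on the lattice are constant, so these moments depend only on the directions of the bonds. Thus
$$\omega_\infty(P)=\mathcal L\big(\mathbb E\,P(\phi^0+\tau)\big), \tag{6.3}$$
where $\tau=(\tau_x,\tau_y)$ is a constant tilt and $\mathcal L$ is a linear functional on polynomials in $\tau$, with $\mathcal L(1)=1$. We shall not need to determine $\mathcal L$.

### 6.3. The current of the wrong chirality

Expand (2.4) in powers of $\xi$, for $X$ in the left summand. The variation of the kinetic action is exactly linear in $\xi$. To first order, $D_t(f)W/W$ equals
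$$-\frac1{4\pi}\int_t\big\langle X,\ \beta(f_x\xi_x+f_y\xi_y)-ik(f_x\xi_y-f_y\xi_x)\big\rangle,$$
where $\xi_x,\xi_y$ are the difference quotients along the legs. For $f=x+iy$ this is proportional to $\beta-k$. The second-order term is a multiple of $k\langle X,[\xi_x,\xi_y]\rangle$, and the remainder is $O(k|\xi|^3)$.

Consequently $\|\bar J^X\|$ is bounded uniformly in $k$. Up to an insertion whose norm tends to zero,
$$\bar J^X=\frac b2\langle X,\bar\partial\phi\rangle+\sum_{t\subset\text{cell}}c_t\big\langle X,[\phi_x(t),\phi_y(t)]\big\rangle . \tag{6.4}$$
Here $\bar\partial\phi$ is the cell average of the $d\bar z$ component of the discrete 1-form $\phi$, and $\phi_x(t),\phi_y(t)$ are its values on the positively oriented legs of $t$. The constants $c_t$ are odd under the rotation of the cell by $\pi$. Hence $\sum_tc_t=0$.

Substitute $\phi=\phi^0+\tau$ in the second term of (6.4). The part quadratic in $\tau$ cancels. The part linear in $\tau$ contains only differences of components of $\phi^0$. The part quadratic in $\phi^0$ has mean zero and covariance $O(|z|^{-4})$. By (6.3) and the asymptotics of the lattice Green function,
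$$G_k(z):=\omega_k\big(\bar J^X(z)\bar J^X(0)\big)\ \longrightarrow\ G_\infty(z)=\text{const}-\frac{b^2}{4\bar z^2}+O(|z|^{-3}).$$

Each $G_k$ is odd under the rotation by $\pi/2$. This has three consequences. The constant vanishes, the contact term $G_k(0)$ vanishes, and the summable remainder has sum zero. The transform of $\bar z^{-2}$ on $\mathbb Z^2\setminus\{0\}$ differs from its continuum transform by a function continuous at the origin, where it vanishes by the same symmetry. Therefore $\hat G_\infty(0,p)\to-\pi b^2/4$ as $p\to0$.

By Lemma 3, $|\nabla_y^3G_k(z)|\le C(1+|z|)^{-3}$ uniformly in $k$. Thus $\hat G_k(0,p)\to\hat G_\infty(0,p)$ for each fixed $p\ne0$. In (4.5), let first $k\to\infty$ and then $p\to0$. This proves (6.1).

Finally, fix $k\ge k_0$. The functions (2.11) are continuous and affine in $\omega$. By Sect. 3 they are locally bounded and equicontinuous in the positions, uniformly in $\omega$. They converge to the same limit at every extreme point. The Choquet-Bishop-de Leeuw theorem [21] and dominated convergence give that limit for every vacuum. This proves Theorem 3. $\square$

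## 7. Conclusions

We have shown that the gerbes of refs. [4, 5], placed in a lattice functional integral, lead to conformally invariant current correlations for every compact connected simple group and every coupling. The curvature of the gerbe fixes the difference of the holomorphic and antiholomorphic levels, and reflection positivity quantizes each of them. At large $k$, a whole interval of bare couplings has exactly the WZW current algebra as its limit. This confirms, for the currents, the infrared fixed point predicted in ref. [1].

Three questions remain open. We expect $n_L=n_R=0$ also for small $k$ and for $\beta\gg k$, but Sect. 6 does not reach those cases. We have not treated the correlations of the field $g$ itself. Finally, currents on the plane do not distinguish $G$ from its universal cover. To see the global structure of the gerbes of ref. [5], one would have to include twisted sectors or surfaces of higher genus.

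## Appendix A

**Proof of Lemma 1.** We use the chessboard estimate [14] in the following form. Suppose that two perpendicular families of mirrors divide a torus into an even by even array of $N$ squares, and that each closed square carries a bounded function of its spins. Then the modulus of the integral of the product is at most the product of the $N$-th roots of the integrals obtained by spreading each function over all the squares by reflections.

The integral $Z_L(K)$ is the trace of a power of a positive transfer operator, in either direction. Doubling one period therefore at most squares it. This gives the monotonicity.

The diagonal mirrors divide the plane into diamonds of four triangles. Embed a planar system in a large torus with diagonal periods, and apply the chessboard estimate. In the limit, a diamond filled with a single kernel $K$ contributes at most $\|K\|^4$. Any other diamond contributes at most the product of the sup norms of its kernels.

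Now embed $F$ in an $L\times L$ torus with axis periods, and apply the chessboard estimate to the small squares. Spreading a square with kernels $K,K'$ fills half of the diamonds with $K$ and the other half with $K'$. Freeze the spins on two cycles and cut the torus open. Only $O(L)$ kernels change, and they stay bounded. The preceding paragraph then bounds the integral by $C^L(\|K\|\|K'\|)^{4L^2-O(L)}$. Letting $L\to\infty$ gives (2.3).

Cutting open $Z_L(K+K')$, expanding and applying (2.3) gives the triangle inequality. If $K\neq0$, its integral against some product of three bounded one-spin functions is non-zero. Place these functions on neighbouring triangles. Then (2.3) gives $\|K\|>0$. $\square$

**Proof of Theorem 1.** A *system* is an assignment $F$ as in Lemma 1 with all $\|F(t)\|\le1$. Let $Z(F)$ be its integral, and put $\mathcal D(F)=-\log|Z(F)|\ge0$.

A mirror defines two folding maps $\pi_\pm$ of the plane onto its half-planes, and hence two systems $F\circ\pi_\pm$. By the Schwarz inequality, the *gain*
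$$\mathcal D(F)-\tfrac12\big(\mathcal D(F\circ\pi_+)+\mathcal D(F\circ\pi_-)\big)$$
is non-negative.

Fix a large box $\mathcal Q$ about the origin, and $\epsilon>0$. We use only folds in mirrors that meet $\mathcal Q$. A *repair* is a change of the kernels inside $\mathcal Q$ that lowers $\mathcal D$ by at least 1. Call $F$ *good* if it equals $w$ on $\mathcal Q$, admits no repair, and has all gains at most $\epsilon$. For a good system, the normalized integral $\omega_F$ has the Gibbs property in $\mathcal Q$, and
$$|\omega_F(O)|\le e\,\|O\|\qquad\text{for }O\text{ in }\mathcal Q. \tag{A.1}$$

*Step 1. For each $m$, some system is good together with all systems obtained from it by at most $m$ folds.*

We have $Z_L(w)\ge1$. Freeze the spins on two cycles at suitable values, cut the torus open, and divide the modified kernels by $\sup|w|$. This gives a system with $\mathcal D\le CL$ that equals $w$ within distance $cL$ of the origin.

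Starting from it, perform $N=\lfloor L^{3/2}\rfloor$ steps. At each step, make one repair if possible, and then a uniformly random fold. Since $\mathcal D\ge0$, the expected number of repairs plus the expected sum of the mean gains is at most $CL$. At a uniformly chosen time, a repair or a gain above $\epsilon$ thus has probability tending to zero as $L\to\infty$.

To find the kernel on a triangle of $\mathcal Q$, trace that triangle back through the folds. Each fold fixes it or reflects it, with equal probabilities. We obtain a symmetric random walk on the reflection group, which has quadratic growth. After $j$ steps this walk is in $\mathcal Q$ with probability at most $C/j$, and its mean square displacement is at most $Cj$ [22].

The kernel can differ from $w$ only if the walk visits $\mathcal Q$ at the time of a repair, or ends at distance more than $cL$. A repair is independent of the later folds. Averaged over time, the probability of these events is therefore at most
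$$C\,\frac{L\log N}{N}+C\,\frac N{L^2}\ \longrightarrow\ 0 .$$
So the system at a uniformly chosen time is good with probability tending to one.

Suppose that some sequence of at most $m$ folds leads from the current system to one that is not good, and take a shortest such sequence. The process follows it with probability bounded below independently of $L$. Hence such a sequence exists with probability tending to zero. This proves Step 1.

*Step 2. Periodic strips.* Fix $M$. For a family of parallel mirrors, let $s$ be the normal coordinate in units of their spacing. Apply the folds $s\mapsto j+|s-j|$ for $j=0,\dots,M$ in turn. The resulting map $\zeta$ equals $|s|$ for $|s|\ge M$, and folds $[-M,M]$ onto a single layer like an accordion.

Let $F$ be given by Step 1, and put
$$F^*=F\circ\zeta_y\circ\zeta_{x+y}\circ\zeta_{x-y}.$$
We take $\mathcal Q$ much larger than $M$, and $m$ so large that $F^*$ and its single folds are good.

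In each of the four directions, adjacent layers of $F^*$ in the strip $|s|\le M$ are mirror images of each other. For the diagonal strips, this holds because $\zeta_{x+y}$ and $\zeta_{x-y}$ commute. Outside $\mathcal Q$, their product maps each of the four arms of the axis strips isometrically to the right horizontal arm, where $\zeta_y$ acts as an accordion. Inside $\mathcal Q$ all kernels equal $w$.

*Step 3. Reflection positivity.* Fix a direction, with mirrors $\ell_j$, $|j|<M$. Let $v_j$ be the integral of the part of $F^*$ above $\ell_j$, as a function of the spins on $\ell_j$. Let $v'_j$ be the conjugate of the integral of the part below. Then $\langle v'_j,v_j\rangle=Z(F^*)$.

Identify $\ell_j$ with $\ell_{j+2}$. By Step 2, consecutive layer operators are mutually adjoint, so $\langle v_j,v_{j+2}\rangle=\|v_{j+1}\|^2$. The same holds for $v'$. Hence $\log\|v_j\|$ and $\log\|v'_j\|$ are convex in $j$. Their sum is constant up to $\epsilon$, since the gains are small. Both are therefore nearly affine.

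Rescale the vectors and the layer operators so that $\|v_0\|=\|v_1\|=\langle v'_j,v_j\rangle=1$. As $\epsilon\to0$ at fixed $M$, all the norms tend to 1, and
$$v'_j-v_j\to0,\qquad v_j-v_{j+2}\to0 .$$

Let $O$ be an insertion in $\mathcal Q$ between $\ell_0$ and $\ell_j$, and let $\hat O$ be the operator of these layers with $O$ inserted. The vectors $\hat Ov_j$, $\hat O^*\hat Ov_j$ and $\hat O^*\hat Ov'_{-j}$ are bounded. Indeed, up to factors tending to 1, their squared norms are expectations of two or four copies of $O$ in single folds of $F^*$, where (A.1) applies. With $\psi=v'_{-j}-v_j$ we get
$$\|\hat O\psi\|^2\le\|\psi\|\,\|\hat O^*\hat O\psi\|\to0 .$$
For two such insertions it follows that
$$\omega_{F^*}(\theta P\cdot O)=\langle\hat Pv'_{-j},\hat Ov_j\rangle=\langle\hat Pv_j,\hat Ov_j\rangle+o(1).$$
The last form is Hermitian and positive. The same argument applies to any fixed mirror in place of $\ell_0$.

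Let $M$ and $\mathcal Q$ grow, with $\epsilon\to0$ fast enough, and take a limit point $\omega$ of the functionals $\omega_{F^*}$. It has properties 2 and 3 of the Definition, and it satisfies (A.1). Let $c$ be the best constant in that bound. Placing a mirror beyond $O$ gives $|\omega(O)|^2\le\omega(\theta O\cdot O)\le c\|O\|^2$. Hence $c\le1$, and $\omega$ is a vacuum. $\square$

## Appendix B

**Proof of Lemma 4.** Fix an oriented mirror direction with normal coordinate $\nu$, and let $P_0=\lim T^m$. By Lemma 3(b), $P_0$ annihilates all lattice differences. Thus the vector $O(z)$ tends to $P_0O$ as $\nu(z)\to+\infty$, uniformly in the tangential position. Consequently, the limit
$$\omega(O',P,O)=\lim\omega\big(O'(z')\cdot P\cdot O(z)\big)=\langle P_0\theta O',\hat P\,P_0O\rangle \tag{B.1}$$
exists for $\nu(z)\to+\infty$ and $\nu(z')\to-\infty$. Here $\hat P$ is a slab operator of $P$.

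Two directions at an angle $\pi/4$ admit a common sequence $(z,z')$. Hence (B.1) is the same for all eight oriented directions. In particular, it is symmetric in $O$ and $O'$. For empty $O'$ it is the limit in the lemma, which we denote by $\omega_O(P)$.

For every mirror, $\omega_O(\theta O)=\|P_0O\|^2\ge0$, and this vanishes exactly when $\omega_O=0$. Suppose that the rotation by $\pi/2$ multiplies $O$ by $\lambda$. The two numbers $\omega_O(\theta O)$ for an axis mirror and an adjacent diagonal mirror then differ by the factor $\bar\lambda$. So $\omega_O=0$ unless $\lambda=1$. This proves the rotation invariance.

It follows that $P\mapsto\omega(\theta O,P,O)$ does not depend on the mirror used for $\theta$. By (B.1), it is a vacuum whenever $\|P_0O\|=1$. By approximation, every unit vector in the range of $P_0$ defines a vacuum.

The product of two operators $P_0\hat PP_0$ is a weak limit of operators of the same form. Their weak closure is therefore a von Neumann algebra on the range of $P_0$, with cyclic vector $\Omega$. By the symmetry of (B.1), $\Omega$ defines a trace on it. If the range of $P_0$ is larger than $\mathbb C\Omega$, the algebra contains a projection $\mathcal E$ with $\mathcal E\Omega\ne0,\Omega$. The trace property then expresses $\omega$ as a mixture of the two distinct vacua defined by $\mathcal E\Omega$ and $(1-\mathcal E)\Omega$. This is impossible for pure $\omega$. $\square$

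**Proof of Lemma 8.** Fix $X$ as in Sect. 4. We derive two independent linear relations for $\mathbf k_+$ and $\mathbf k_-$.

*The sum of the levels.* Let $\Phi$ be a linear combination of products of currents at points with $y>2$, constants included. Let $\Phi_a$ be its rescaled lattice version, and put $\sigma_a(O)=\omega(\theta\Phi_a\cdot O\cdot\Phi_a)$. We claim that
$$\langle\theta\Phi\,(\mathbf k_++\mathbf k_-)\,\Phi\rangle\le2\pi\rho\,\langle\theta\Phi\,\Phi\rangle . \tag{B.2}$$

Choose real smooth functions $f\neq0$ and $\vartheta$ supported in $(-1,1)$, with $0\le\vartheta\le1$, $\vartheta=1$ near 0, and $\vartheta$ monotone on each half-line. For small $\epsilon$, put $s=\epsilon/a$ and
$$h_j=s\Big[f\Big(\frac{j+1}s\Big)-f\Big(\frac js\Big)\Big],\qquad A(m)=\sum_jh_jD_x(j+im),\qquad \Gamma(m)=\frac1s\operatorname{Re}\sigma_a\big(A(m)A(0)\big).$$

For $1\le|m|\le s$, Lemmas 3 and 5 bound the norm of $A(m)A(0)$ in the slab $|y|\le1/2a$ by
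$$C\sum_{|j|,|j'|\le s}(|j-j'|+|m|)^{-2}\le Cs/|m| .$$
Move $\Phi_a$ vertically by $m+1$, leaving $\theta\Phi_a$ in place. The configuration becomes symmetric about the mirror $y=(m+1)/2$, so its expectation is non-negative. The vector $\Phi_a$ is $T^{\lfloor1/a\rfloor}$ applied to a bounded vector. The move therefore costs at most $Ca|m|$ times the slab norm. Hence
$$\Gamma(m)\ge-Ca\qquad(1\le|m|\le s).$$

For fixed $m$, Lemma 6 and dominated convergence give $\Gamma(m)\to\Gamma_0(m)\|f'\|_2^2\langle\theta\Phi\,\Phi\rangle$. Let $\vartheta_m$ be the mean of $\vartheta(m/s)$ and $\vartheta((m+1)/s)$. By the definition of $\rho$,
$$\liminf_{a\to0}\sum_m\vartheta_m\Gamma(m)\ge-\rho\,\|f'\|_2^2\,\langle\theta\Phi\,\Phi\rangle-C\epsilon . \tag{B.3}$$

On the other hand, apply (2.7) with the test function $sf(x/s)\vartheta(y/s)$. It shows that the sum in (B.3) converges to
$$-\epsilon^2\operatorname{Re}\int f(x)\vartheta'(y)f'(x')\,\big\langle\theta\Phi\;D_y(\epsilon(x+iy))\,D_x(\epsilon x')\,\Phi\big\rangle\,dx\,dy\,dx' .$$
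As $\epsilon\to0$ only the double poles survive, and the limit is
$$-\frac{\langle\theta\Phi(\mathbf k_++\mathbf k_-)\Phi\rangle}{4\pi^2}\int f(x)\vartheta'(y)f'(x')\operatorname{Im}\frac1{(x-x'+iy)^2}\,dx\,dy\,dx' .$$
Integration by parts in $x$ produces a Poisson kernel. As the support of $\vartheta$ shrinks, the integral tends to $2\pi\|f'\|_2^2$. This proves (B.2).

By (4.4), $2\pi\rho=k_++k_-$. The Hermitian form $\langle\theta\Phi'(2\pi\rho-\mathbf k_+-\mathbf k_-)\Phi\rangle$ is thus positive and vanishes at $\Phi=\Phi'=1$. The Schwarz inequality and translation invariance give, for all $\Phi$,
$$\langle(\mathbf k_++\mathbf k_-)\Phi\rangle=(k_++k_-)\langle\Phi\rangle . \tag{B.4}$$

*The second relation.* Take two discs centred on the real axis, with crossing boundaries, away from the points of $\Phi$. Let $f$ and $h$ be their smoothed indicators. The supports of $df$ and $dh$ are disjoint on the real axis, and $\int_{y>0}df\wedge dh=\pm1$.

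Let $D^\pm(f)$ be the sum of $D_t(f(a\,\cdot))$ over the upper or the lower half-plane. By (2.7) and (2.6),
$$\omega\big(D^-(h)D^+(f)\Phi_a\big)-\omega\big(D^-(f)D^+(h)\Phi_a\big)=\omega\big([D^+(f),D^+(h)]\Phi_a\big)\ \longrightarrow\ \mp2i\kappa\langle\Phi\rangle .$$
On the left, the currents sit at separated points, so the limit may be computed from (5.1).

The regular part of the product of the two currents is smooth near the discs and divergence free in each variable. Its contributions to the two terms cancel by Stokes' theorem. The double poles contribute $c\langle\mathbf k_+\Phi\rangle+\bar c\langle\mathbf k_-\Phi\rangle$, with a constant $c$ independent of $\Phi$. Therefore
$$\langle(c\,\mathbf k_++\bar c\,\mathbf k_-)\Phi\rangle=\mp2i\kappa\langle\Phi\rangle . \tag{B.5}$$
Taking $\Phi=1$ shows that $c$ is not real, since $\kappa\ne0$. Relations (B.4) and (B.5) are thus independent, and their solution is $\langle\mathbf k_\pm\Phi\rangle=k_\pm\langle\Phi\rangle$. $\square$
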